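\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{concl}{Conclusion}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Self-similar decay without scattering]{Self-similar decay without
scattering for the focusing mass-subcritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing Schr\"odinger equation with nonlinearity $|u|^pu$, in any
dimension $d$, for all powers $\max(2/d,4/(d+2))<p<4/d$. We construct solutions
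with finite energy and variance which are asymptotically self-similar. They
decay and contain no soliton, but they scatter neither in $\Sigma$ nor in the
critical weighted space, whose norm grows like $\sqrt{\log t}$. Their decay rate
is the fastest possible for a solution which does not scatter. A lens transform
leads to a stationary equation with repulsive harmonic potential. At large
frequency, the obstruction to solving it is exponentially small. We show that
it vanishes infinitely often by means of Landau's theorem on Laplace transforms
of positive functions.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
 i\partial_tu+\frac12\Delta u=-|u|^pu,\qquad (t,x)\in\R\times\R^d,\ d\ge1,
\end{equation}
in the range
\begin{equation}\label{eq:range}
 \max\Big(\frac2d,\frac4{d+2}\Big)<p<\frac4d .
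\end{equation}
For $d\le2$, these are all the short range, mass-subcritical powers. We set
\[
 s=\frac2p-\frac d2,\qquad \kappa=\frac d2-\frac1p=\frac d4-\frac s2,\qquad
 \eta=\kappa p=\frac{dp}2-1 .
\]
Then \eqref{eq:range} reads $0<s<\min(1,d/2)$, and we have $\kappa>0$,
$0<\eta<1$. Let $U_0(t)=e^{i\frac t2\Delta}$ and
$\Sigma=\{f\in H^1(\R^d):\ xf\in L^2(\R^d)\}$. The Fourier transform
$\mathcal Ff=\widehat f$ is unitary on $L^2$. Every datum in $\Sigma$ generates
a global solution $u\in C(\R;\Sigma)$ \cite{Caz}. We say that $u$
\emph{scatters} in a given space if $U_0(-t)u(t)$ converges in that space as
$t\to+\infty$.

Two kinds of behavior are classical. Small data scatter in $\Sigma$
\cite{CW92,NO}, while standing waves, and more generally sums of solitons, do
not decay. Much less is known on what lies in between. The scale invariant
quantity in this problem is
\begin{equation}\label{eq:crit}
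 \big\||x|^sU_0(-t)u(t)\big\|_{L^2}.
\end{equation}
Masaki \cite{Ma15,Ma17} proved the existence of minimal non-scattering
solutions in weighted spaces. In contrast with the mass-critical case, they are
not standing waves, and their large time behavior was left open. Killip,
Masaki, Murphy and Visan \cite{KMMV} showed that in the range \eqref{eq:range},
a solution for which \eqref{eq:crit} remains bounded scatters. Their proof
isolates a self-similar scenario as the only possible obstruction, and excludes
it by using the bound on \eqref{eq:crit}. This raises the question whether the
scenario can occur once the bound is dropped: can a solution in $\Sigma$ fail
to scatter by spreading at the scale $|x|\approx\sqrt t$, with no soliton?

We answer positively, for every $d$ and every $p$ in \eqref{eq:range}. To our
knowledge, no such solution was known for any value of $(d,p)$. The function
$t^{-1/p+i\mu}e^{i|x|^2/(2t)}\Phi(x/\sqrt t)$ solves \eqref{eq:nls} if and
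only if
\begin{equation}\label{eq:profile}
 \Delta\Phi+i\,(y\cdot\nabla\Phi+2\kappa\Phi)-2\mu\Phi+2|\Phi|^p\Phi=0,
 \qquad y\in\R^d.
\end{equation}
Below, a \emph{symbol of order $\nu$} is a function whose derivatives of order
$j$ are $\mathcal O(|y|^{\nu-j})$ as $|y|\to\infty$, for all $j\ge0$.

\begin{theorem}\label{th:profile}
Assume \eqref{eq:range}. There are arbitrarily large $\mu>0$ for which
\eqref{eq:profile} has a smooth radial solution $\Phi$ which never vanishes and
satisfies, for some $c\in\C\setminus\{0\}$,
\begin{equation}\label{eq:tail}
 \log\Phi(y)=\log c-(2\kappa+2i\mu)\log|y|+\text{a symbol of order }-2\eta .
\end{equation}
\end{theorem}

These profiles are not in $L^2$, but they can be truncated. We put
$q_c=2d/(d-2s)$, and $2^*=2d/(d-2)$ ($2^*=\infty$ if $d\le2$). Note that
$q_c<2^*$.

\begin{theorem}\label{th:main}
Assume \eqref{eq:range}, and let $(\mu,\Phi,c)$ be as in
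Theorem~\ref{th:profile}. Let $\ell\in C^\infty(\R^d;\C)$ vanish for
$|\xi|\le2$, have bounded derivatives of all positive orders, and satisfy
$\RE\ell(\xi)\le C-|\xi|$. There exists a solution $u\in C(\R;\Sigma)$ to
\eqref{eq:nls} such that, as $t\to+\infty$,
\begin{equation}\label{eq:main}
 \Big\|U_0(-t)\Big(u(t)-t^{-\frac1p+i\mu}e^{i\frac{|x|^2}{2t}}
 \Phi\Big(\frac x{\sqrt t}\Big)e^{\ell(x/t)}\Big)\Big\|_\Sigma
 =\mathcal O(t^{-\eta}).
\end{equation}
In addition:
\begin{itemize}
\item $u$ scatters in $H^1$, to the state $u_+\notin\Sigma$ given by
\[
 \widehat u_+(\xi)=e^{id\pi/4}c\,|\xi|^{-2\kappa-2i\mu}e^{\ell(\xi)} .
\]
\item For $q_c<q<2^*$, we have
$\|u(t)\|_{L^q}\sim\|\Phi\|_{L^q}\,t^{-\frac1p+\frac d{2q}}$.
\item $u$ does not scatter in the weighted spaces: for some $C_*>0$,
\begin{align*}
 \|xU_0(-t)u(t)\|_{L^2}&=\|\nabla\Phi\|_{L^2}\,t^{\frac{1-s}2}+\mathcal O(1),\\
 \big\||x|^sU_0(-t)u(t)\big\|_{L^2}^2&=C_*\log t+\mathcal O(1).
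\end{align*}
\end{itemize}
\end{theorem}

\begin{remark}
The result of \cite{KMMV} thus becomes false if \eqref{eq:crit} is allowed to
grow like $\sqrt{\log t}$, even for data in $\Sigma$. By scaling, the solutions
can be taken arbitrarily small in $H^1$.
\end{remark}

\begin{remark}
The decay rate is optimal. For $q_c<q<2^*$ and $q\ge p+2$, a solution such that
$\|u(t)\|_{L^q}=o(t^{-1/p+d/(2q)})$ scatters in $\Sigma$; see
Proposition~\ref{prop:decay}. So Theorem~\ref{th:main} identifies the exact
threshold at which decay ceases to imply scattering in $\Sigma$.
\end{remark}

\begin{remark}
We do not prove that the minimal solutions of \cite{Ma15,Ma17} are among those
constructed here, and we do not study stability.
\end{remark}

\begin{remark}
At infinity, a radial solution to \eqref{eq:profile} is in general a combination
of $|y|^{-2\kappa-2i\mu}$ and $e^{-i|y|^2/2}|y|^{-2/p+2i\mu}$. The second term
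corresponds to a tail $|x|^{-2/p}$ for $u$, which has infinite variance. The
self-similar solutions of \cite{CW98} come from small data with this
homogeneity. The point of \eqref{eq:tail} is that the second term is absent,
which is a large amplitude phenomenon.

If $\kappa$ is replaced with $1/p$, the same condition defines self-similar
blow-up profiles for the mass-supercritical equation. These have been computed
numerically \cite{BCR}, constructed near the critical power \cite{KL,BMR}, and
constructed with computer assistance in the three-dimensional cubic case
\cite{DS}. Our argument is different, and requires no smallness of $s$.
\end{remark}

The proof has three steps. In \S\ref{sec:reduc}, we turn \eqref{eq:profile}
into a stationary equation with a quadratic potential. This use of a lens
transform appears in \cite{KW,Ca} for $p=4/d$ and the attractive oscillator;
here the oscillator is repulsive. We then regard $1/\mu$ as a semi-classical
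parameter and expand about a self-similar Euler flow, as is done in \cite{MRRS}
for the defocusing equation. In \S\ref{sec:construct}, we solve the equation
along rays of the complex plane, and show that the solution is real for a
sequence of values of $\mu$. The mechanism is related to the dispersion
relations of Bender and Wu \cite{BW}, but no Stokes constant has to be computed.
Theorem~\ref{th:main} is inferred in \S\ref{sec:end}, by solving from infinity
in the spirit of \cite{BoW}. The appendix contains the decay criterion.

\section{Reduction of the problem}\label{sec:reduc}

\subsection{Pseudo-conformal and lens transforms}

For $t>0$, let $\tau=1/t$ and
\begin{equation}\label{eq:pc}
 u(t,x)=t^{-d/2}e^{i\frac{|x|^2}{2t}}\,v\Big(\frac1t,\frac xt\Big).
\end{equation}
Then \eqref{eq:nls} becomes
\begin{equation}\label{eq:v}
 -i\partial_\tau v+\frac12\Delta v+\tau^{\eta-1}|v|^pv=0,
\end{equation}
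and the usual factorization of $U_0(t)$ gives
\begin{equation}\label{eq:factor}
 \mathcal F\big(U_0(-t)u(t)\big)=e^{id\pi/4}U_0(\tau)v(\tau).
\end{equation}
A solution $\Phi$ to \eqref{eq:profile} yields the solution
$v_{\rm ss}(\tau,\xi)=\tau^{-\kappa-i\mu}\Phi(\xi/\sqrt\tau)$ to \eqref{eq:v}.

Next, let $\eps=1/(2\mu)$ and
$\Phi(y)=\mu^{1/p}e^{-i|y|^2/4}\Psi(r)$, with $r=\sqrt\eps\,|y|$. Equation
\eqref{eq:profile} is equivalent to
\[
 \eps^2\Big(\Psi''+\frac{d-1}r\Psi'\Big)
 +\Big(\frac{r^2}4-1+|\Psi|^p-i\eps s\Big)\Psi=0 .
\]
We look for $\Psi=\exp\big(\sigma+\frac i\eps\int_0^rw\big)$, with $\sigma$ even
and $w$ odd, both real. This gives
\begin{align}
 \eps^2\Big(\sigma''+\frac{d-1}r\sigma'+(\sigma')^2\Big)
 &=w^2-\frac{r^2}4+1-e^{p\sigma},\label{eq:bern}\\
 w'+\Big(\frac{d-1}r+2\sigma'\Big)w&=s.\label{eq:cont}
\end{align}
This system is holomorphic, so it makes sense for complex $r$ and $\eps$.

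\subsection{The limit system}

Take $\eps=0$, and write $z=r^2$, $w_0=rW(z)$, $e^{p\sigma_0}=h(z)$. Introduce
\[
 Q=\frac14-W^2,\qquad \Omega^2=ph+4zW^2,\qquad B=sW-(d-1)W^2-\frac14 .
\]
Then \eqref{eq:bern}--\eqref{eq:cont} become
\begin{equation}\label{eq:euler}
 h=1-zQ,\qquad 2z\frac{dW}{dz}=s-dW-\frac{4zWB}{\Omega^2},
\end{equation}
and these relations imply
\begin{equation}\label{eq:euler2}
 \frac{dh}{dz}=\frac{phB}{\Omega^2},\qquad
 2z\Omega^2\frac{dW}{dz}=ph(s-dW)+4zQW .
\end{equation}
Since $s<\min(1,d/2)$, we have $B<0$ for $0\le W\le1/2$. Indeed, $sW<1/4$ if
$d=1$, and $sW-(d-1)W^2\le s^2/(4(d-1))<1/4$ if $d\ge2$.

\begin{lemma}\label{lem:euler}
System \eqref{eq:euler} has a real analytic solution on the whole line
$z\in\R$, with $W(0)=s/d$, for which $W$, $h$ and $\Omega^2$ are positive. It
extends holomorphically to thin sectors about the two half-axes. As
$|z|\to\infty$ in these sectors:
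\begin{itemize}
\item near the positive axis, $W=\frac12+\mathcal O(1/z)$ and
$h=h_\infty z^{-\eta}(1+\mathcal O(1/z))$, with $h_\infty>0$;
\item near the negative axis, $W$, $-h/z$ and $-\Omega^2/z$ have positive limits.
\end{itemize}
\end{lemma}

\begin{proof}
Near the origin, the equation reads $2z\,dW/dz+dW=s+zH(z,W)$, with $H$
holomorphic and $H(0,s/d)>0$. The formula
$W(z)=\frac12\int_0^1t^{d/2-1}(s+tzH(tz,W(tz)))\,dt$ and the contraction
principle give a holomorphic solution, with $W'(0)>0$.

\smallskip
\noindent{\bf First case: $z>0$.}
By \eqref{eq:euler2}, $h$ remains positive, $W'>0$ when $W=s/d$, and $W'<0$ when
$W=1/2$. Hence $s/d<W<1/2$, the solution is global, and $h$ decreases. For
$|z|$ large and $|h|\le2$, we have
$W=(\frac14-\frac{1-h}z)^{1/2}=\frac12+\mathcal O(1/z)$. Then
\eqref{eq:euler2} is a scalar equation of the form
$zh'/h=-\eta+\mathcal O(1/z)$. We integrate it along the axis, then along arcs
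of circles.

\smallskip
\noindent{\bf Second case: $z=-\varrho<0$.}
Let $\Gamma(W)=\frac p4-(p+4)W^2$ and
\[
 W_*=\frac{ps}{pd+4}=\frac s{2(d+s)}<\frac sd .
\]
We have $\Omega^2=p+\varrho\,\Gamma(W)$, and
\begin{equation}\label{eq:neg}
 2\varrho\,\Omega^2\frac{dW}{d\varrho}=p(s-dW)-(pd+4)\varrho\,Q\,(W-W_*).
\end{equation}
As long as $\Omega^2>0$, this shows that $W_*<W<s/d$, so that
$h=1+\varrho Q\ge1$. By \eqref{eq:euler},
\[
 \frac{d\Omega^2}{d\varrho}=\Gamma(W)-(p+4)W(s-dW)
 -\frac{4(p+4)\varrho W^2B}{\Omega^2}.
\]
If $\Omega^2$ is small, then $\varrho$ is bounded from below, and the right hand
side is positive because $B<0$. So $\Omega^2$ stays away from zero, and the
solution is global.

Since $\Omega^2\le p+C\varrho$, \eqref{eq:neg} shows that for each $\nu>0$,
$\varrho\,dW/d\varrho\le-c_\nu<0$ whenever $W\ge W_*+\nu$ and $\varrho$ is large.
Therefore $W\to W_*$. Using $4/p=d+2s$, we compute
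\[
 \Gamma(W_*)=\frac{p(d+2s)(d-s^2)}{4(d+s)^2}>0 .
\]
This gives the three limits on the axis. Moreover, \eqref{eq:neg} has the form
$\varrho\,dW/d\varrho=\mathcal G(W,1/\varrho)$, where $\mathcal G$ is
holomorphic near $(W_*,0)$ and vanishes there. Gronwall's lemma on arcs of
circles extends the solution and the limits to a sector.
\end{proof}

\subsection{The equations for the remainder}

We use $\zeta=\int_0^r\Omega\,dr$ as a new variable, and write
$\partial=d/d\zeta$, $\Delta_\zeta=\partial^2+\frac{d-1}\zeta\partial$. The map
$r\mapsto\zeta$ is odd, and is a diffeomorphism of the real axis and of the
imaginary axis. In a sector about each half-axis, it is equivalent to a constant
multiple of $r^2$ at infinity. Hence for some small $\delta>0$, fixed from now
on, it has a holomorphic inverse on each of the sets
\begin{align*}
 \mathcal S_0&=\{|\zeta|<5\delta\}\cup\{|\arg\zeta|<3\delta\},\\
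 \mathcal S_1&=\{|\zeta|<5\delta\}\cup\{|\arg\zeta-\pi/2|<3\delta\}.
\end{align*}
We define the weight $\omega=\jp\zeta^{-1}$ on $\mathcal S_0$, and $\omega=1$ on
$\mathcal S_1$. Let
\[
 \lambda=\frac{4w_0^2}{\Omega^2},\qquad a=\frac{s\zeta}{w_0\Omega},\qquad
 \beta=\frac{d-1}{r\Omega}-\frac{d-1}\zeta+\frac{\partial\Omega}\Omega .
\]
These functions are holomorphic; $\lambda$ and $a$ are even, and $\beta$ is odd.
Note that $1-\lambda=ph/\Omega^2$. Lemma~\ref{lem:euler} and Cauchy's
estimates give, up to decreasing $\delta$:
\begin{itemize}
\item $\lambda$, $a$, $\jp\zeta\beta$ and $\jp\zeta\partial\sigma_0$ are bounded,
and each derivative gains a factor $\jp\zeta^{-1}$;
\item at the origin, $\lambda=\mathcal O(\zeta^2)$ and $a=d+\mathcal O(\zeta^2)$;
\item $1-\lambda=\mathcal O(\omega)$, and $a(1-\lambda)$ has a positive limit at
infinity in $\mathcal S_1$.
\end{itemize}

We seek a solution to \eqref{eq:bern}--\eqref{eq:cont} of the form
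\begin{equation}\label{eq:ansatz}
 \sigma=\sigma_0+n,\quad w=w_0e^{-m},\qquad
 n=X+\frac\lambda2Y,\quad m=2X-(1-\lambda)Y .
\end{equation}
Thus $we^{2\sigma}=w_0e^{2\sigma_0}e^Y$, and \eqref{eq:cont} becomes
\begin{equation}\label{eq:Y}
 \zeta\partial Y=a(e^m-1).
\end{equation}
Let $E(x)=e^x-1-x$. Dividing \eqref{eq:bern} by $\Omega^2$, and using
$\frac\lambda2m+(1-\lambda)n=X$, we get
\[
 \eps^2\big(\Delta_\zeta\sigma+\beta\partial\sigma+(\partial\sigma)^2\big)+X
 =\frac\lambda4E(-2m)-\frac{1-\lambda}pE(pn).
\]
In the left hand side, we eliminate $\partial Y$ and $\partial^2Y$ thanks to
\eqref{eq:Y}. This creates no singularity at the origin, since $Y$ is multiplied
by $\lambda=\mathcal O(\zeta^2)$. With $Z=(X,Y)$, the system
\eqref{eq:bern}--\eqref{eq:cont} is therefore equivalent to
\begin{equation}\label{eq:S}
 (\eps^2\Delta_\zeta+1)X=F(Z),\qquad
 \zeta\partial Y+a(1-\lambda)Y=2aX+G(Z),
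\end{equation}
where $G(Z)=aE(m)$ and
\[
 F(Z)=\frac\lambda4E(-2m)-\frac{1-\lambda}pE(pn)-(\eps\partial X)^2
 -\eps^2b_1(\zeta,X,Y)\partial X-\eps^2b_0(\zeta,X,Y).
\]
The functions $b_0,b_1$ are holomorphic, real for real arguments, and
respectively even and odd in $\zeta$. They are $\mathcal O(\jp\zeta^{-1})$ for
bounded $X,Y$.

Define the pointwise quantity
$|Z|_\omega=\omega^{-1}(|X|+|\eps\partial X|)+|Y|$. We have
$|m|\le C\omega|Z|_\omega$ and $|n|\le C|Z|_\omega$. Hence $G(0)=0$,
$|F(0)|\le C|\eps|^2\omega$, and for $|Z|_\omega,|\widetilde Z|_\omega\le1$,
\begin{equation}\label{eq:lip}
 |F(Z)-F(\widetilde Z)|+|G(Z)-G(\widetilde Z)|\le
 C\omega\big(|\eps|+|Z|_\omega+|\widetilde Z|_\omega\big)
 |Z-\widetilde Z|_\omega .
\end{equation}
These estimates also hold on $\mathcal S_0$ with $\omega$ replaced by $1$. In
that case we write simply $|Z|$.

\begin{lemma}\label{lem:sector}
Let $\eps>0$ be small. Suppose that \eqref{eq:S} has a solution which is
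holomorphic near the origin and in the sector $|\arg\zeta|<\delta$, even near
the origin, real on the real axis, and satisfies $|Z|\le\eps$. Then the
corresponding function $\Phi$ has the properties stated in
Theorem~\ref{th:profile}.
\end{lemma}

\begin{proof}
Clearly $\Phi$ is a smooth radial solution which does not vanish. The functions
$\sigma-\sigma_0$ and $\log(w/w_0)$ are holomorphic and small in a sector about
the positive $r$-axis. In smaller sectors, we infer
$e^{p\sigma}=\mathcal O(r^{-2\eta})$, $\sigma'=\mathcal O(r^{-1})$ and
$\sigma''=\mathcal O(r^{-2})$. Since $\eta<1$, \eqref{eq:bern} gives
$w=\frac r2-\frac1r+\mathcal O(r^{-1-2\eta})$. Then \eqref{eq:cont} gives
$\sigma'=-\frac{2\kappa}r+\mathcal O(r^{-3})$. We integrate these two relations,
and obtain \eqref{eq:tail} from Cauchy's estimates.
\end{proof}

\begin{concl}
Theorem~\ref{th:profile} follows if the assumption of Lemma~\ref{lem:sector}
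holds for a sequence $\eps\to0^+$.
\end{concl}

\section{Construction of the profiles}\label{sec:construct}

\subsection{Solutions on rays}

Consider a ray $\zeta=e^{i\vartheta}t$, $t\ge0$, where $|\vartheta|\le2\delta$
or $|\vartheta-\pi/2|\le2\delta$. We regard functions on this ray as radial
functions on $\R^d$, so that $\Delta_\zeta=e^{-2i\vartheta}\Delta$. For
$\eps\in\C\setminus\{0\}$, we call $(\eps,\vartheta)$ \emph{admissible} if
$\arg\eps-\vartheta$ is at distance at least $\delta/2$ from $\pi\Z$.

In that case, $\mathcal R=(\eps^2\Delta_\zeta+1)^{-1}$ is equal to
$k^2(k^2-\Delta)^{-1}$, where $k^2=-e^{2i\vartheta}/\eps^2$ and
$\RE k\ge|k|\sin(\delta/2)$. Its convolution kernel $K$ is a Bessel potential,
and satisfies
\begin{equation}\label{eq:kernel}
 \int_{\R^d}\big(|K(y)|+|\eps\nabla K(y)|\big)e^{c_0|y|/|\eps|}\,dy\le C,
\end{equation}
where $c_0,C>0$ depend only on $d$ and $\delta$.

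The solution to $\zeta\partial Y+a(1-\lambda)Y=f$ which is bounded at the origin
is given by
\[
 (\mathcal Tf)(t)=\int_0^t\exp\Big(-\int_{t'}^ta(1-\lambda)\frac{dt''}{t''}\Big)
 f(t')\,\frac{dt'}{t'} .
\]
Near the origin, $a(1-\lambda)=d+\mathcal O(t^2)$. At infinity, this coefficient
is $\mathcal O(1/t)$ in $\mathcal S_0$, and has a positive limit in
$\mathcal S_1$. In both cases,
\begin{equation}\label{eq:T}
 |(\mathcal Tf)(t)|\le C\sup_{t'\le t}\,\omega(t')^{-1}|f(t')| .
\end{equation}

\begin{lemma}\label{lem:ray}
For $(\eps,\vartheta)$ admissible and $|\eps|$ small, \eqref{eq:S} has a solution
on the ray, with $X\in C^1(\R^d)$, $Y\in C(\R^d)$ and
$\sup|Z|_\omega\le C|\eps|^2$. The number $A(\eps,\vartheta)=X(0)$ is
holomorphic in $\eps$, and locally constant in $\vartheta$. For $\eps>0$,
$A(\eps,\pi/2)$ is real.
\end{lemma}

\begin{proof}
Consider the map $Z\mapsto Z^\sharp$ defined by
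\[
 X^\sharp=\mathcal RF(Z),\qquad Y^\sharp=\mathcal T\big(2aX^\sharp+G(Z)\big).
\]
By \eqref{eq:kernel}, $\mathcal R$ and $\eps\partial\mathcal R$ are uniformly
bounded on $\omega L^\infty$. In view of \eqref{eq:lip} and \eqref{eq:T}, the
map is a contraction on a fixed small ball for the norm $\sup|Z|_\omega$, and it
sends $0$ to a point of size $\mathcal O(|\eps|^2)$. This gives the solution, as
the uniform limit of the iterates $Z_j$ issued from $0$.

The independence of $\vartheta$ follows from dilation analyticity, as in
\cite{AC}. Allow $\vartheta$ to be complex, which only changes the
parametrization of the ray of argument $\RE\vartheta$. By induction on $j$,
$Z_j(e^{i\vartheta}t)$ is holomorphic in $(\eps,\vartheta)$ for each $t$. So $A$
is holomorphic in $(\eps,\vartheta)$. It does not depend on $\IM\vartheta$,
hence it is locally constant in $\vartheta$. Finally, for $\eps>0$ and
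$\vartheta=\pi/2$, the parities of the coefficients show that all the iterates
are real.
\end{proof}

\begin{lemma}\label{lem:exp}
There are $c,C>0$ such that, if $(\eps,\vartheta)$ and $(\eps,\vartheta')$ are
admissible and $|\eps|$ is small,
\[
 |A(\eps,\vartheta)-A(\eps,\vartheta')|\le Ce^{-c/|\eps|}.
\]
\end{lemma}

\begin{proof}
We first build an approximate solution on a disc, by an iteration stopped after
a number of steps of order $1/|\eps|$, as in \cite{Nei}. Starting from $Z_0=0$,
define even holomorphic functions by
\[
 X_{j+1}=F(Z_j)-\eps^2\Delta_\zeta X_j,\qquad
 Y_{j+1}=\mathcal T\big(2aX_{j+1}+G(Z_j)\big),
\]
where $\mathcal T$ acts along every ray. Let $\|\cdot\|_j$ be the supremum of
$|X|+|Y|$ on the disc of radius $4\delta-jM|\eps|$, where $M$ is a large
constant, and $j\le J+1$ with $J=\lfloor\delta/(M|\eps|)\rfloor$. When passing
from one disc to the next, Cauchy's estimates bound $\eps\partial$ by $C/M$. On
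even functions, they bound $\eps^2\Delta_\zeta$ by $C/M^2$. By induction,
\eqref{eq:lip} and \eqref{eq:T} show that $\|Z_j\|_j\le C|\eps|^2$ and
\[
 \|Z_{j+1}-Z_j\|_{j+1}\le C(M^{-2}+|\eps|)\|Z_j-Z_{j-1}\|_j
 \le\frac12\|Z_j-Z_{j-1}\|_j ,
\]
provided that $M$ is large and $|\eps|$ is small. Hence on $|\zeta|\le2\delta$,
the function $Z^*=Z_J$ satisfies $|Z^*|\le C|\eps|^2$, and solves \eqref{eq:S}
up to an error $\mathcal O(2^{-J})=\mathcal O(e^{-c/|\eps|})$.

Let $Z$ be the solution of Lemma~\ref{lem:ray} on an admissible ray. Put
\[
 N=\sup_{t\le\delta}e^{-c_0t/|\eps|}|Z-Z^*|(t).
\]
Let $\chi$ be a cut-off, equal to $1$ for $t\le\delta$ and to $0$ for
$t\ge2\delta$. The function $f=(\eps^2\Delta_\zeta+1)(\chi(X-X^*))$ is bounded.
For $t\le\delta$, it satisfies $|f|\le C|\eps||Z-Z^*|+Ce^{-c/|\eps|}$. Thus,
with a smaller $c$,
\[
 \sup_te^{-c_0t/|\eps|}|f(t)|\le C|\eps|N+Ce^{-c/|\eps|}.
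\]
By \eqref{eq:kernel}, the same weighted bound holds for $X-X^*$ and
$\eps\partial(X-X^*)$ on $t\le\delta$. By \eqref{eq:T}, it also holds for
$Y-Y^*$, since the weight is decreasing. So
$N\le C|\eps|N+Ce^{-c/|\eps|}$, and
$|A(\eps,\vartheta)-X^*(0)|\le Ce^{-c/|\eps|}$. As $X^*(0)$ does not depend on
$\vartheta$, the lemma follows.
\end{proof}

\subsection{Real initial values}

We use Landau's theorem \cite[Chapter~II, Theorem~5b]{Wid}: if the Laplace
transform of a nonnegative function has a finite abscissa of convergence, then
this abscissa is a singular point of the transform.

\begin{lemma}\label{lem:landau}
Let $D$ be holomorphic near the set
$\{\nu\in\C:\ |\nu|\ge\nu_0,\ -\pi/2\le\arg\nu\le0\}$, and satisfy
$|D(\nu)|\le Ce^{-c|\nu|}$ there. Then $\IM D$ has a zero on $[\nu_0,\infty)$.
\end{lemma}

\begin{proof}
Otherwise, up to changing the sign of $D$, we have $\IM D>0$ on
$[\nu_0,\infty)$. For $k<0$, let
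$L(k)=\int_{\nu_0}^\infty D(\nu)e^{k\nu}d\nu$. We can deform the path into the
arc $|\nu|=\nu_0$ joining $\nu_0$ to $-i\nu_0$, followed by the half-line from
$-i\nu_0$ to $-i\infty$. The new integral is holomorphic in the strip
$|\IM k|<c$, and is $\mathcal O(e^{\nu_0k})$ for $k\ge0$. Therefore the Laplace
transform
\[
 \int_{\nu_0}^\infty\IM D(\nu)\,e^{k\nu}d\nu
 =\frac1{2i}\Big(L(k)-\overline{L(\bar k)}\Big)
\]
continues analytically along the whole real axis. By Landau's theorem, it
converges for every real $k$, and so it is $\mathcal O(e^{\nu_0k})$ as
$k\to+\infty$. But it is larger than
$e^{(\nu_0+1)k}\int_{\nu_0+1}^\infty\IM D$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:real}
There are arbitrarily small $\eps>0$ such that $A(\eps,-\delta)$ is real.
\end{proposition}

\begin{proof}
For $-\delta/2\le\arg\eps\le\pi/2+\delta/2$, both $(\eps,-\delta)$ and
$(\eps,\pi/2+\delta)$ are admissible. By Lemmas~\ref{lem:ray} and~\ref{lem:exp},
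\[
 D(\nu)=A(1/\nu,-\delta)-A(1/\nu,\pi/2+\delta)
\]
satisfies the assumptions of Lemma~\ref{lem:landau} for every large $\nu_0$. For
$\eps>0$, all the angles between $\pi/2$ and $\pi/2+\delta$ are admissible, so
$A(\eps,\pi/2+\delta)=A(\eps,\pi/2)$ is real. Hence
$\IM D(\nu)=\IM A(1/\nu,-\delta)$ for real $\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:profile}}

Let $\eps>0$ be small, with $A=A(\eps,-\delta)\in\R$. We check the assumption of
Lemma~\ref{lem:sector}.

Set $M=2d$, and consider first the disc $|\zeta|\le2M\eps$. In the variable
$\zeta/\eps$, the first equation in \eqref{eq:S} is Bessel's equation with
source $F(Z)$, on a disc of fixed radius. We solve it with $X(0)=A$ and
$\partial X(0)=0$, by integration along rays. By \eqref{eq:lip}, \eqref{eq:T}
and the contraction principle, \eqref{eq:S} has a unique small even holomorphic
solution on this disc with $X(0)=A$, and $|Z|\le C\eps^2$. It is real on the
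real axis. The same contraction on a single ray shows that it coincides with the
solution of Lemma~\ref{lem:ray} on $\arg\zeta=-\delta$. By reflection, $Z$
continues along both rays $\arg\zeta=\pm\delta$, where $|Z|\le C\eps^2$.

It remains to fill in the sector. For $T\ge M\eps$, let $I_T$ be the segment
$\{\RE\zeta=T,\ |\arg\zeta|\le\delta\}$. Suppose that $Z$ extends
holomorphically to the part of the closed sector where $\RE\zeta\le T$, with
$|Z|\le\eps$ on $I_T$. Then $|F|+|G|\le C\eps^2$ on $I_T$. The functions
$X_\pm=\eps\partial X\pm iX$ satisfy, for $\zeta=T+iy\in I_T$,
\[
 \eps\frac{dX_\pm}{dy}=\mp X_\pm+iF-i\frac{(d-1)\eps}\zeta\,\eps\partial X .
\]
We integrate $X_+$ from the lower end of $I_T$, and $X_-$ from the upper end.
The data at both ends are $\mathcal O(\eps^2)$, so
\[
 \sup_{I_T}|X_\pm|\le C\eps^2+\frac{d-1}M\sup_{I_T}|\eps\partial X| .
\]
Since $2\eps\partial X=X_++X_-$ and $M=2d$, we get
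$|X|+|\eps\partial X|\le C\eps^2$ on $I_T$. The second equation in \eqref{eq:S}
then gives $|\partial Y|\le C(|Y|+\eps^2)/T$, on a segment of length
$2T\tan\delta$. Thus $|Z|\le C\eps^2<\eps/2$ on $I_T$, with $C$ independent of
$T$.

Away from the origin, \eqref{eq:S} is a regular holomorphic differential
equation, so bounded solutions can be continued. A continuity argument in $T$
shows that $Z$ extends to the whole sector, with $|Z|\le\eps$. The theorem now
follows from Proposition~\ref{prop:real} and Lemma~\ref{lem:sector}.\qed

\section{End of the proof of Theorem~\ref{th:main}}\label{sec:end}

We work with \eqref{eq:v}, near $\tau=0$. By \eqref{eq:pc} and
\eqref{eq:factor}, the estimate \eqref{eq:main} follows from
\begin{equation}\label{eq:goal}
 \|v(\tau)-v_{\rm ss}(\tau)e^\ell\|_\Sigma=\mathcal O(\tau^\eta).
\end{equation}

\subsection{An approximate solution}

A function $v=e^\phi$ solves \eqref{eq:v} if and only if $\mathcal P(\phi)=0$,
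where
\[
 \mathcal P(\phi)=-i\partial_\tau\phi
 +\frac12\big(\Delta\phi+\nabla\phi\cdot\nabla\phi\big)
 +\tau^{\eta-1}e^{p\RE\phi}.
\]
For $\xi\ne0$ and $L\ge1$, we put
\begin{align*}
 \phi_{00}&=\log c-(2\kappa+2i\mu)\log|\xi|+\ell(\xi),\\
 \phi^L&=\phi_{00}+\sum_{1\le j+k\le L}\tau^{j+k\eta}\phi_{jk}(\xi).
\end{align*}
Expand $\tau\mathcal P(\phi^L)$ in powers of $\tau$ and $\tau^\eta$, viewed as
independent variables. The coefficient of index $(j,k)$ is the sum of
$-i(j+k\eta)\phi_{jk}$ and of terms involving only coefficients of lower total
index. We choose $\phi_{jk}$ inductively so as to cancel it.

On $|\xi|\ge1$, the functions $\nabla\phi_{00}$ and $e^{p\RE\phi_{00}}$ are
bounded with all their derivatives. Hence so are the other $\phi_{jk}$, and
\begin{equation}\label{eq:res}
 \tau\mathcal P(\phi^L)=\mathcal O(\tau^{\eta(L+1)})\quad\text{on }|\xi|\ge1,
\end{equation}
together with all derivatives in $\xi$.

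For $0<|\xi|<2$, we have $\ell=0$, and $\phi_{jk}$ is a multiple of
$|\xi|^{-2j-2k\eta}$. In that region,
\[
 \phi^L=-(\kappa+i\mu)\log\tau+\varphi^L(\xi/\sqrt\tau).
\]
The same formula holds for $\phi_{\rm ss}=\log v_{\rm ss}$, with
$\varphi=\log\Phi$ in place of $\varphi^L$. We have
\[
 i(y\cdot\nabla\varphi+2\kappa)-2\mu+\Delta\varphi
 +\nabla\varphi\cdot\nabla\varphi+2e^{p\RE\varphi}=0,
\]
and $\varphi^L$ solves this equation up to a symbol of order $-2\eta(L+1)$. By
\eqref{eq:tail}, $\varphi-\varphi^L$ is a symbol of order $-2\eta$. Suppose that
it is of order $-\nu<0$. Subtracting the two equations, we see that
$y\cdot\nabla(\varphi-\varphi^L)$ is of order $-\min(\nu+2\eta,2\eta(L+1))$. The
same then holds for $\varphi-\varphi^L$, which is radial and tends to zero. By
iteration, $\varphi-\varphi^L$ is of order $-2\eta(L+1)$. Thus on
$1\le|\xi|\le3/2$,
\begin{equation}\label{eq:match}
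 \phi_{\rm ss}-\phi^L=\mathcal O(\tau^{\eta(L+1)}),
\end{equation}
and this estimate is preserved by $\partial_\xi$ and $\tau\partial_\tau$.

Let $\theta$ be a real cut-off, equal to $1$ for $|\xi|\le1$ and to $0$ for
$|\xi|\ge3/2$. Define
\[
 v_{\rm a}=\exp\big(\theta\phi_{\rm ss}+(1-\theta)\phi^L\big).
\]
This function solves \eqref{eq:v} up to an error $\mathcal E$, which vanishes
for $|\xi|\le1$. By \eqref{eq:res}, \eqref{eq:match}, \eqref{eq:tail} and the
decay of $e^\ell$,
\begin{equation}\label{eq:err}
 \|\mathcal E(\tau)\|_\Sigma=\mathcal O(\tau^{\eta(L+1)-1}),\qquad
 \|v_{\rm a}(\tau)-v_{\rm ss}(\tau)e^\ell\|_\Sigma=\mathcal O(\tau^\eta).
\end{equation}
Moreover, $\Phi$ and $\nabla\Phi/\Phi$ are bounded. So there is a constant
$C_0$, \emph{independent of $L$}, such that for $\tau\le\tau_0(L)$,
\begin{equation}\label{eq:typeI}
 \tau^{\eta-1}|v_{\rm a}|^p\le\frac{C_0}\tau,\qquad
 |\nabla v_{\rm a}|\le\frac{C_0}{\sqrt\tau}|v_{\rm a}| .
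\end{equation}

\subsection{The exact solution}

We look for $v=v_{\rm a}+g$. Let $f(z)=|z|^pz$ and
$\mathcal N(g)=f(v_{\rm a}+g)-f(v_{\rm a})$. We have to solve
\begin{equation}\label{eq:duhamel}
 g(\tau)=-i\int_0^\tau U_0(\tau'-\tau)
 \big((\tau')^{\eta-1}\mathcal N(g)+\mathcal E\big)(\tau')\,d\tau'.
\end{equation}
The following pointwise estimates hold:
\begin{align*}
 |\mathcal N(g_1)-\mathcal N(g_2)|
 &\le C\big(|v_{\rm a}|^p+|g_1|^p+|g_2|^p\big)|g_1-g_2|,\\
 |\nabla\mathcal N(g)|
 &\le C\big(|v_{\rm a}|^p+|g|^p\big)\big(|\nabla g|+C_0\tau^{-1/2}|g|\big).
\end{align*}
The second one is valid even when $p<1$. It follows from \eqref{eq:typeI} and
from the inequality $|Df(z+g)-Df(z)|\,|z|\le C(|z|^p+|g|^p)|g|$, which is checked
by distinguishing the cases $|g|\le|z|/2$ and $|g|>|z|/2$.

Let $(\gamma,p+2)$ be a Schr\"odinger admissible pair, and
$S_\tau=L^\infty(0,\tau;L^2)\cap L^\gamma(0,\tau;L^{p+2})$. For $N$ large,
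consider the set of functions $g$ such that
\[
 \|g\|_{S_\tau}+\|\xi g\|_{S_\tau}+\tau^{1/2}\|\nabla g\|_{S_\tau}\le\tau^N,
 \qquad 0<\tau\le\tau_0 .
\]
It is complete for the distance $\sup_\tau\tau^{-N}\|g_1-g_2\|_{S_\tau}$. We
apply Strichartz estimates \cite{Caz} to \eqref{eq:duhamel}, and to its images
under $\xi$ and $\nabla$. Relatively to the above bounds, the contributions are
as follows.
\begin{itemize}
\item The terms containing $|v_{\rm a}|^p$ are estimated in $L^1L^2$. By
\eqref{eq:typeI}, they are $\mathcal O(1/N)$, with a constant independent of
$L$.
\item The terms containing $|g|^p$ are estimated in $L^{\gamma'}L^{(p+2)'}$, on
dyadic intervals. H\"older's inequality gives
$\||g|^pk\|_{L^{\gamma'}L^{(p+2)'}}\le
\tau^{1-dp/4}\|g\|_{S_\tau}^p\|k\|_{S_\tau}$, so they are
$\mathcal O(\tau_0^{Np-1})$.
\item The commutator of $\xi$ with $\Delta$ contributes
$\mathcal O(\tau_0^{1/2})$.
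\item The source $\mathcal E$ contributes $\mathcal O(\tau_0^{\eta(L+1)-N})$.
\end{itemize}
We fix $N$ large, then $L$ such that $\eta(L+1)>N$, and finally $\tau_0$ small.
The right hand side of \eqref{eq:duhamel} then maps our set into itself, and is
a contraction. This yields a solution $v\in C((0,\tau_0];\Sigma)$ to
\eqref{eq:v}, which satisfies \eqref{eq:goal} by \eqref{eq:err}. Formula
\eqref{eq:pc} defines a solution to \eqref{eq:nls} in $\Sigma$ for
$t\ge1/\tau_0$, and it extends to all times.

\subsection{Large time behavior}

By \eqref{eq:tail},
\[
 |v_{\rm ss}|\le C|\xi|^{-2\kappa},\qquad
 |\nabla v_{\rm ss}|\le C|\xi|^{-2\kappa-1},\qquad
 v_{\rm ss}\xrightarrow[\tau\to0]{}v_0:=c|\xi|^{-2\kappa-2i\mu}.
\]
Recall that $4\kappa=d-2s$. In particular $\nabla\Phi\in L^2$, and
$\Phi\in L^q$ for $q>q_c$. Together with \eqref{eq:goal}, these bounds show that
$v-v_{\rm ss}$ is bounded in $L^q$ for $q_c<q<2^*$, and that
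\begin{equation}\label{eq:grad}
 \|\nabla(v-v_{\rm ss})(\tau)\|_{L^2}=\mathcal O(1).
\end{equation}
By scaling, we infer
\[
 \|v(\tau)\|_{L^q}=\tau^{\frac d{2q}-\kappa}\|\Phi\|_{L^q}+\mathcal O(1),\qquad
 \|\nabla v(\tau)\|_{L^2}=\tau^{\frac{s-1}2}\|\nabla\Phi\|_{L^2}+\mathcal O(1).
\]
In view of \eqref{eq:pc} and \eqref{eq:factor}, these are the stated asymptotics
for $\|u(t)\|_{L^q}$ and $\|xU_0(-t)u(t)\|_{L^2}$.

By dominated convergence, $\jp\xi v(\tau)\to\jp\xi v_0e^\ell$ in $L^2$. Since
also $\tau\nabla v(\tau)\to0$ in $L^2$, \eqref{eq:factor} shows that
$U_0(-t)u(t)\to u_+$ in $H^1$. We have $u_+\notin\Sigma$, because $\nabla v_0$
is not square integrable near the origin.

Finally, \eqref{eq:crit} is equal to $\|v(\tau)\|_{\dot H^s}$. Write
$\mathsf d(k,z)=\|k(\cdot+z)-k\|_{L^2}$, so that
\[
 \|k\|_{\dot H^s}^2=C_{d,s}\int_{\R^d}\mathsf d(k,z)^2\,|z|^{-d-2s}\,dz .
\]
By homogeneity, $\mathsf d(v_0,z)=C_1|z|^s$ with $0<C_1<\infty$. Let
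$\nu=\min(2\eta,s/2)$. Splitting the integral at $|y|=2|z|$ and using
\eqref{eq:tail}, we find $\mathsf d(\Phi-v_0,z)\le C|z|^{s-\nu}$ for $|z|\ge1$.
We also have $\mathsf d(\Phi,z)\le|z|\,\|\nabla\Phi\|_{L^2}$. By \eqref{eq:grad},
\[
 \mathsf d(v(\tau),z)=\tau^{s/2}\,\mathsf d(\Phi,z/\sqrt\tau)+\mathcal O(|z|).
\]
So the region $\sqrt\tau\le|z|\le1$ contributes $C_*\log(1/\tau)+\mathcal O(1)$
to $\|v(\tau)\|^2_{\dot H^s}$, with $C_*>0$, and the region $|z|\le\sqrt\tau$
contributes $\mathcal O(1)$. So does the region $|z|\ge1$, because $v$ is
bounded in $L^2$. This completes the proof of Theorem~\ref{th:main}.\qed

\appendix

\section{Faster decay implies scattering}

The following criterion is a variant of those in \cite{CW92}. We include its
proof to justify the optimality of the rate in Theorem~\ref{th:main}.

\begin{proposition}\label{prop:decay}
Assume \eqref{eq:range}, and let $q_c<q<2^*$ with $q\ge p+2$. There exists
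$\eps_0>0$ such that every solution $u\in C(\R;\Sigma)$ to \eqref{eq:nls} with
\[
 \limsup_{t\to+\infty}t^{\frac1p-\frac d{2q}}\|u(t)\|_{L^q}<\eps_0
\]
scatters in $\Sigma$.
\end{proposition}

\begin{proof}
Define $b$, $\rho$ and $\gamma$ by
\[
 \frac1b=\frac1p-\frac d{2q},\qquad 1-\frac2\rho=\frac pq,\qquad
 \frac2\gamma=\frac{dp}{2q}.
\]
The pair $(\gamma,\rho)$ is Schr\"odinger admissible. Let $J(t)=x+it\nabla$. For
$\mathsf A\in\{\mathrm{Id},\nabla,J\}$, the operator $\mathsf A$ commutes with
the linear equation, and
\begin{equation}\label{eq:holder}
 \|\mathsf A(|u|^pu)\|_{L^{\gamma'}(I;L^{\rho'})}\le
 C\|u\|^p_{L^b(I;L^q)}\|\mathsf Au\|_{L^\gamma(I;L^\rho)} .
\end{equation}
For $I=[T,2T]$ with $T$ large, we have $\|u\|_{L^b(I;L^q)}\le\eps_0$. If
$\eps_0$ is small, Strichartz estimates give
$\sup_I\|Ju\|_{L^2}\le(1+C\eps_0^p)\|Ju(T)\|_{L^2}$. Hence
$\|Ju(t)\|_{L^2}=\mathcal O(t^{C\eps_0^p})$. The Gagliardo--Nirenberg inequality
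applied to $e^{-i|x|^2/(2t)}u$ then yields
\[
 \|u(t)\|_{L^q}=\mathcal O\big(t^{-\frac d2+\frac dq+C\eps_0^p}\big).
\]
The condition $q>q_c$ means that $\frac d2-\frac dq>\frac1b$. For $\eps_0$ small,
we thus have $u\in L^b([1,\infty);L^q)$. Using \eqref{eq:holder} on
$[T,\infty)$ with $T$ large, we conclude that
$\mathsf A(|u|^pu)\in L^{\gamma'}([T,\infty);L^{\rho'})$ for the three
operators. So $U_0(-t)u(t)$ converges in $\Sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} J.~Aguilar and J.-M.~Combes, \emph{A class of analytic
perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys.
\textbf{22} (1971), 269--279.

\bibitem{BMR} Y.~Bahri, Y.~Martel and P.~Rapha\"el, \emph{Self-similar blow-up
profiles for slightly supercritical nonlinear Schr\"odinger equations}, Ann.
Henri Poincar\'e \textbf{22} (2021), 1701--1749.

\bibitem{BW} C.~M. Bender and T.~T. Wu, \emph{Anharmonic oscillator. II. A study
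of perturbation theory in large order}, Phys. Rev. D \textbf{7} (1973),
1620--1636.

\bibitem{BoW} J.~Bourgain and W.~Wang, \emph{Construction of blowup solutions
for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann.
Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 197--215.

\bibitem{BCR} C.~J. Budd, S.~Chen and R.~D. Russell, \emph{New self-similar
solutions of the nonlinear Schr\"odinger equation with moving mesh
computations}, J. Comput. Phys. \textbf{152} (1999), 756--789.

\bibitem{Ca} R.~Carles, \emph{Rotating points for the conformal NLS scattering
operator}, Dyn. Partial Differ. Equ. \textbf{6} (2009), 35--51.

\bibitem{Caz} T.~Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant
Lecture Notes in Mathematics, vol.~10, Amer. Math. Soc., 2003.

\bibitem{CW92} T.~Cazenave and F.~B. Weissler, \emph{Rapidly decaying solutions
of the nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{147} (1992),
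75--100.

\bibitem{CW98} T.~Cazenave and F.~B. Weissler, \emph{Asymptotically self-similar
global solutions of the nonlinear Schr\"odinger and heat equations}, Math. Z.
\textbf{228} (1998), 83--120.

\bibitem{DS} R.~Donninger and B.~Sch\"orkhuber, \emph{Self-similar blowup for
the cubic Schr\"odinger equation}, arXiv preprint, 2024.

\bibitem{KW} O.~Kavian and F.~B. Weissler, \emph{Self-similar solutions of the
pseudo-conformally invariant nonlinear Schr\"odinger equation}, Michigan Math.
J. \textbf{41} (1994), 151--173.

\bibitem{KMMV} R.~Killip, S.~Masaki, J.~Murphy and M.~Visan, \emph{Large data
mass-subcritical NLS: critical weighted bounds imply scattering}, NoDEA
Nonlinear Differential Equations Appl. \textbf{24} (2017), Art.~38.

\bibitem{KL} N.~Kopell and M.~Landman, \emph{Spatial structure of the focusing
singularity of the nonlinear Schr\"odinger equation: a geometrical analysis},
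SIAM J. Appl. Math. \textbf{55} (1995), 1297--1323.

\bibitem{Ma15} S.~Masaki, \emph{A sharp scattering condition for focusing
mass-subcritical nonlinear Schr\"odinger equation}, Commun. Pure Appl. Anal.
\textbf{14} (2015), 1481--1531.

\bibitem{Ma17} S.~Masaki, \emph{On minimal nonscattering solution for focusing
mass-subcritical nonlinear Schr\"odinger equation}, Comm. Partial Differential
Equations \textbf{42} (2017), 626--653.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On
blow up for the energy super critical defocusing nonlinear Schr\"odinger
equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{NO} K.~Nakanishi and T.~Ozawa, \emph{Remarks on scattering for
nonlinear Schr\"odinger equations}, NoDEA Nonlinear Differential Equations Appl.
\textbf{9} (2002), 45--68.

\bibitem{Nei} A.~I. Neishtadt, \emph{The separation of motions in systems with
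rapidly rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984), 133--139.

\bibitem{Wid} D.~V. Widder, \emph{The Laplace transform}, Princeton University
Press, 1941.

\end{thebibliography}

\end{document}
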